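\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Ac}{{\mathcal A}}
\newcommand{\Uc}{{\mathcal U}}
\newcommand{\Vc}{{\mathcal V}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\jj}{\langle j\rangle}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]

\title[Gaussian sums with a prescribed linear term]{The almost sure
growth of Gaussian exponential sums with a prescribed linear term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the growth of Gaussian exponential sums in any number of
variables, for every linear term and almost every quadratic form. It
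follows that the bounds of Marklof and Welsh are optimal. In one
variable, the law found by Fedotov and Klopp for a typical linear term
holds for a given one exactly under a condition of Brjuno type.
\vskip.4cm\par\noindent\textsc{R\'esum\'e.}
Nous d\'eterminons la croissance des sommes exponentielles gaussiennes
en dimension quelconque, pour tout terme lin\'eaire et presque toute
forme quadratique.
\end{abstract}
\maketitle

Fix $d\geq1$ and write $e(z)=e^{2\pi iz}$. For a real symmetric
$d\times d$ matrix $a$ and a vector $b\in\R^d$, let
\[
S(N,a,b)=\sum_{n\in\{0,\dots,N-1\}^d}
e\left(-\frac{n\cdot an}2+n\cdot b\right).
\]
Given a non increasing function $g:[0,\infty)\to(0,\infty)$, we study
\[
\Lambda(a,b,g)=\limsup_{N\to\infty}\ g(\ln N)\,\frac{|S(N,a,b)|}{N^{d/2}}.
\]

For $d=1$, Fiedler, Jurkat and K\"orner \cite{FJK} showed that
$\Lambda(a,0,g)$ is finite for almost every $a$ exactly when
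$\sum g^4(l)<\infty$. Fedotov and Klopp \cite[Theorem 0.1]{FK} proved
that, for almost every pair $(a,b)$, the right condition is
$\sum g^6(l)<\infty$. Their proof averages over $b$, so it exhibits no
value of $b$ obeying this law.

For $d\geq2$, Marklof and Welsh, improving on Cosentino and Flaminio
\cite{CF}, proved that $\Lambda$ is finite for almost every $a$ and all
$b$ if $\sum g^{2d+2}(l)<\infty$ \cite{MW1}, and for almost every
$(a,b)$ if $\sum g^{2d+4}(l)<\infty$ \cite{MW2}. The question of lower
bounds is raised in \cite[Section 1]{MW1} and appears to have remained
open. Related tail estimates, which concern a single large $N$, are
found in \cite{CM,CO} for $d=1$ and in \cite{GMO} for smooth sums with
$d\geq2$ and $b=0$.

We give the exact criterion for every $d$ and every $b$. Let
$\|\cdot\|$ be the distance to the nearest integer point, and let
\[
s_l=s_l(b)=\min\{s\geq1;\ \|sb\|\leq se^{-l}\}
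\]
be the least denominator of a rational point within $e^{-l}$ of $b$.
With $\varphi$ denoting Euler's function, put
\[
w(s,\eta)=
\begin{cases}
\eta+s^{-d}&\text{if }d\geq2,\\
\eta&\text{if }d=1\text{ and }s\eta\geq1,\\
\varphi(s)/s^2&\text{if }d=1\text{ and }s\eta<1,
\end{cases}
\]
and
\[
\Sigma(b,g)=\sum_{l\geq1}g^{2d+2}(l)\,w\big(s_l,g^2(l)\big).
\]

\begin{Th}\label{th:main}
There is a constant $C$, depending only on $d$, with the following
property. For every $b\in\R^d$ and every non increasing $g$, one has,
for almost every $a$,
\begin{align}
\Sigma(b,g)<\infty\quad&\Longrightarrow\quad\Lambda(a,b,g)\leq C,
\label{eq:conv}\\
\Sigma(b,g)=\infty\quad&\Longrightarrow\quad\Lambda(a,b,g)\geq1/C.
\label{eq:div}
\end{align}
Hence, for almost every $a$,
\[
\Lambda(a,b,g)<\infty\quad\Longleftrightarrow\quad
\Sigma(b,cg)<\infty\ \text{ for some }c>0.
\]
\end{Th}

For $d\geq2$ the factor $c$ plays no role: $\Lambda$ is almost surely
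$0$ or $\infty$ according as
$\sum\big(g^{2d+4}(l)+g^{2d+2}(l)s_l^{-d}\big)$ converges or diverges.
For rational $b$ the test series is $\sum g^{2d+2}(l)$, so the
condition of \cite{MW1} is necessary. The next result identifies the
linear terms that behave like typical ones.

\begin{Th}\label{th:brjuno}
For $b\in\R^d$, the following are equivalent:
\begin{enumerate}
\item for every non increasing $g$ and almost every $a$,
$\Lambda(a,b,g)$ is finite if and only if $\sum g^{2d+4}(l)<\infty$;
\item $\sum_l s_l^{-d(d+2)}<\infty$.
\end{enumerate}
For $d=1$, condition {\rm(2)} means that $b$ is irrational and that the
denominators $q_k$ of its convergents satisfy
$\sum_kq_k^{-3}\ln q_{k+1}<\infty$.
\end{Th}

Condition (2) holds as soon as one coordinate of $b$ is neither
rational nor a Liouville number, since $s_l$ then grows exponentially.
Thus Theorem~\ref{th:brjuno} contains \cite[Theorem 0.1]{FK} and shows
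that the condition of \cite{MW2} is necessary. Intermediate rates also
occur.

\begin{Th}\label{th:log}
Let $b\in\R^d$ and $\sigma=\liminf\ln s_l/\ln l\in[0,\infty]$. For
almost every $a$,
\[
\limsup_{N\to\infty}\frac{\ln\big(N^{-d/2}|S(N,a,b)|\big)}{\ln\ln N}
=\max\left(\frac1{2d+4},\frac{1-d\sigma}{2d+2}\right).
\]
Every value in $[\frac1{2d+4},\frac1{2d+2}]$ is taken for some $b$.
\end{Th}

For $d=1$ the factor $c$ in Theorem~\ref{th:main} cannot be dropped. In
section~\ref{sec:example} we construct $b$ and $g$ such that
$0<\Lambda(a,b,g)<\infty$ for almost every $a$.

In section~\ref{sec:Z} we express smoothed sums through a function on a
space of lattices, following the point of view of \cite{Ma,CM,MW1}.
Section~\ref{sec:est} bounds $S(N,a,b)$ from above and below in terms
of a trajectory in this space. In section~\ref{sec:proof} we deduce
Theorem~\ref{th:main} from three statements about the dynamics, which
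are proved in section~\ref{sec:dyn}. Section~\ref{sec:cor} contains the
remaining proofs.

Throughout, $|\cdot|$ is the Euclidean or the operator norm. Implied
constants depend only on $d$ unless otherwise stated. The threshold
meant by ``$l$ large'' may depend on $a$, $b$ and $g$.

\section{The function $Z$}\label{sec:Z}

\subsection{A space of lattices}
We write vectors of $\R^{2d}$ as pairs of vectors of $\R^d$. Let
$G={\rm Sp}(2d,\R)$ and $J(u,v)=(v,-u)$. For $a,x\in\Sym_d(\R)$ and
$\nu\in{\rm GL}_d(\R)$, put
\[
U_a=\begin{pmatrix}I&0\\a&I\end{pmatrix},\quad
V_x=\begin{pmatrix}I&x\\0&I\end{pmatrix},\quad
L_\nu=\begin{pmatrix}\nu&0\\0&\nu^{-T}\end{pmatrix},\quad
D_t=L_{e^{-t}I}.
\]
In the coordinates $U_\alpha L_\nu V_x$, and also in the coordinates
$oL_\nu V_x$ with $o\in G$ orthogonal, the Haar measure of $G$ is
$|\det\nu|^{d+1}$ times the product of the Haar measures of the three
factors.

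Let $\Gamma$ be the subgroup of ${\rm Sp}(2d,\Z)$ preserving the parity
of $k_1\cdot k_2$, where $k=(k_1,k_2)\in\Z^{2d}$. It contains the
principal congruence subgroup $\Gamma(2)$, the matrix $J$, the $L_\nu$
with $\nu\in{\rm GL}_d(\Z)$, and the $U_x$, $V_x$ with $x$ integral and
of even diagonal. Since $J\in\Gamma$, it is stable under transposition.
Euclid's algorithm, run with these matrices, shows that $\Gamma$ is
transitive on the primitive $k$ with $k_1\cdot k_2$ even.

Let $\T=\R/\Z$, and let $Y$ be the quotient of $G\times\T^{2d}$ by
$(h,\theta)\sim(h\gamma,\gamma^T\theta)$, $\gamma\in\Gamma$. The
formulas
\[
h_1[h,\theta]=[h_1h,\theta],\qquad\xi\cdot[h,\theta]=[h,\theta+h^T\xi]
\]
define a transitive action of $G\ltimes\R^{2d}$ on $Y$. We give $Y$ the
distance induced by a right invariant Riemannian metric on this group.
The height $\hgt(y)$ is the least value of $|h|$ over the
representatives $(h,\theta)$ of $y$.

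By a \emph{Lagrangian} we mean a primitive sublattice $W\subset\Z^{2d}$
of rank $d$ on which the symplectic form vanishes. We use two
consequences of Siegel's reduction theory \cite{Bo}. For every $h\in G$
there is a Lagrangian $W$ such that $hW$ has a basis of vectors of
length $O(1)$. Moreover,
\begin{equation}\label{eq:height}
\hgt([h,\theta])\ll\max_{k\in\Z^{2d}\setminus\{0\}}|hk|^{-1}.
\end{equation}

For fixed $b$, the trajectory we need is $y_l(a)=[D_lU_a,(b,0)]$. It
depends only on the class of $a$ in the torus $\Sym_d(\R)/2\Sym_d(\Z)$.
Integrals of functions of $y_l(a)$ are taken over this torus, with
total mass one. Note that
\begin{equation}\label{eq:shift}
y_l(a+e^{-2m}a')=D_{l-m}U_{a'}\,y_m(a).
\end{equation}

\subsection{Smoothed sums}
For a Schwartz function $\Ac$ on $\R^{2d}$, define
\[
Z(\Ac,[h,\theta])=\sum_{k\in\Z^{2d}}(-1)^{k_1\cdot k_2}\,
e(\theta\cdot k)\,\Ac(hk).
\]
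This does not depend on the representative. For real
$f\in C_c^\infty(\R^d)$, let
\[
\Ac_f(u,v)=\int_{\R^d}f(t+u/2)f(t-u/2)\,e(-t\cdot v)\,dt.
\]
For $j\in\Z^d$, put $\jj=j_1+\dots+j_d$ and
$E_j=L_{{\rm diag}(e^{j_1},\dots,e^{j_d})}$.

\begin{Le}\label{le:id}
Let $r={\rm diag}(e^{l-j_1},\dots,e^{l-j_d})$, $z\in\R^d$ and
$\xi=(0,-r^{-1}z)$. Then
\[
\Big|\sum_{n\in\Z^d}f\big(r^{-1}(n-z)\big)\,
e\Big(-\frac{n\cdot an}2+n\cdot b\Big)\Big|^2
=e^{dl-\jj}\,Z\big(\Ac_f,\xi\cdot E_jy_l(a)\big).
\]
\end{Le}

\begin{proof}
Let $f_1=f(r^{-1}(\cdot-z))$. Expand the square, and call $k_1$ the
difference of the two indices and $t$ their half sum. This gives
\[
\sum_{k_1\in\Z^d}e(k_1\cdot b)\sum_{t\in\Z^d+k_1/2}
f_1(t+k_1/2)f_1(t-k_1/2)\,e(-t\cdot ak_1).
\]
By Poisson's formula, the inner sum is
$\sum_{k_2}(-1)^{k_1\cdot k_2}\Ac_{f_1}(k_1,ak_1+k_2)$. Finally,
$\Ac_{f_1}(u,v)=\det r\;e(-z\cdot v)\,\Ac_f(r^{-1}u,rv)$.
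\end{proof}

Given $(h,\theta)$ and a Lagrangian $W$, let $\Delta$ be the covolume
of $hW$ in its span, and let
\[
\rho=\min\{|\xi|;\ \xi\cdot hk\equiv2\theta\cdot k\ ({\rm mod}\ 1)
\text{ for all }k\in W\}.
\]
The next lemma is a variant of the cusp estimates of \cite{MW1,MW2}.

\begin{Le}\label{le:Z}
For each $y=[h,\theta]$ there is a Lagrangian $W$ such that
\[
|Z(\Ac,\xi\cdot y)|\ll\Delta^{-1}\Big(1+\frac\rho{1+|\xi|}\Big)^{-1},
\qquad\xi\in\R^{2d},
\]
uniformly for $\Ac$ in a bounded subset of the Schwartz space.
\end{Le}

\begin{proof}
Choose $W$, depending only on $h$, so that $hW$ has a bounded basis.
The action of $\xi$ changes $\rho$ by at most $2|\xi|$, so we may
assume $\xi=0$. Let $H$ be the span of $hW$. The dual lattice of $hW$
in $H$ is $c$-separated for some $c=c(d)>0$. The orthogonal projections
$p\in H^\perp$ of the distinct cosets of $hW$ in $h\Z^{2d}$ are also
$c$-separated. Indeed, a vector of $h\Z^{2d}\setminus hW$ has a nonzero
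integer symplectic product with some basis vector of $hW$, and this
product depends only on its projection.

On each coset of $W$, the factor $(-1)^{k_1\cdot k_2}e(\theta\cdot k)$
is a constant times a character of $W$ whose square is
$e(2\theta\cdot k)$. The vectors $\xi'\in H$ representing this
character form a coset of the dual lattice, and all satisfy
$|\xi'|\geq\rho/2$. By Poisson's formula in $H$, the coset with
projection $p$ contributes
\[
\ll\Delta^{-1}(1+|p|)^{-d-1}\sum_{\xi'}(1+|\xi'|)^{-d-2}
\ll\Delta^{-1}(1+|p|)^{-d-1}(1+\rho)^{-1}.
\]
It remains to sum over $p$.
\end{proof}

\section{Upper and lower estimates for the sums}\label{sec:est}

\subsection{Decomposition of the cube}
As in \cite{CM,MW1}, we split the cutoff into smooth pieces. Let $l$ be
a large integer and $N\leq e^{l+1}$. Fix a smooth probability density
$\vartheta$ supported in $[-1/4,1/4]$. For $0\leq i\leq l$, let
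$\chi_i$ be the convolution of $e^{i-l}\vartheta(e^{i-l}\,\cdot)$ with
the indicator of $[-1/2,N-1/2]$, and let $\chi_{-1}=0$. On $\Z$, the
function $\chi_l$ equals that indicator. So
\[
S(N,a,b)=\sum_{j\in\{0,\dots,l\}^d}S_j,
\]
where $S_j$ is the sum with weight
$\prod_i(\chi_{j_i}-\chi_{j_i-1})(n_i)$.

For $i\geq1$, $\chi_i-\chi_{i-1}$ is the difference of two translates
of $f_*(e^{i-l}\,\cdot)$, where $f_*(t)=\int_{t/e}^t\vartheta$. The
function $\chi_0(e^l\,\cdot)$ stays in a bounded subset of
$C_c^\infty$. Therefore $S_j$ consists of at most $2^d$ sums as in
Lemma~\ref{le:id}, with $|\xi|\ll e^{\jj}$ and with $f$ in a fixed
bounded subset of $C_c^\infty(\R^d)$. In particular, if
$y_l(a)=[h,\theta]$, then
\begin{equation}\label{eq:Sj}
|S_j|^2\ll e^{dl-\jj}\sum_{k\in\Z^{2d}}\Omega(E_jhk),\qquad
\Omega(u,v)={\bf1}_{|u|\leq C}\prod_{i=1}^d(1+|v_i|)^{-2}.
\end{equation}
Put $R=R_l=\lceil4\ln l\rceil$.

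\begin{Le}\label{le:tail}
For almost every $a$, as $l\to\infty$,
\[
\max_{N\leq e^{l+1}}\ \sum_{j\notin[0,R]^d}|S_j|=o(e^{dl/2}).
\]
\end{Le}

\begin{proof}
Take $h=D_lU_a$ in \eqref{eq:Sj}. The sum over $k$ does not depend on
$N$, and we claim that its mean over $a$ is $O(1)$. The terms with
$k_1=0$ give $O(1)$. There are $O(e^{dl-\jj})$ other values of $k_1$.
For each of them $ak_1$ is uniformly distributed in $\T^d$, so the sum
over $k_2$ has mean $O(e^{\jj-dl})$. This proves the claim.

Hence the quantity in the lemma, divided by $e^{dl/2}$, has mean
$O(e^{-R/2})=O(l^{-2})$, which is summable in $l$.
\end{proof}

We call $a$ \emph{regular} if it satisfies Lemma~\ref{le:tail}.

\subsection{The upper bound}
For $\eta>0$ and $K\geq1$, let $\Uc(\eta,K)$ be the set of $y\in Y$
admitting a Lagrangian with $\Delta(1+\rho/K)\leq\eta$.

\begin{Pro}\label{pro:up}
Let $a$ be regular, $l$ large and $0<\eta\leq1$. Put $K_j=e^{\jj}$ and
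$\eta_j=\eta K_j^{-1+1/(2d+2)}$. If $E_jy_l(a)\notin\Uc(\eta_j,K_j)$
for all $j\in\{0,\dots,R\}^d$, then
$|S(N,a,b)|\ll e^{dl/2}\eta^{-1/2}$ for all $N\leq e^{l+1}$.
\end{Pro}

\begin{proof}
For these $j$, Lemmas~\ref{le:id} and~\ref{le:Z} give
$|S_j|^2\ll e^{dl}\eta^{-1}e^{-\jj/(2d+2)}$. Take square roots, sum
over $j$ and use Lemma~\ref{le:tail}.
\end{proof}

\subsection{The lower bound}
Fix $\varepsilon=1/(100d)$. Let $\Vc(\delta)$ be the set of points
having a representative $(h,\theta)$, $\theta=(\theta_1,\theta_2)$,
with
\begin{equation}\label{eq:V}
h=U_\alpha L_{\delta\nu}V_x,\qquad|\alpha|\leq\varepsilon,\quad
|\nu-I|\leq\varepsilon,\quad\|\theta_1\|\leq\varepsilon\delta.
\end{equation}
For $h$ of this form,
\begin{equation}\label{eq:hk}
hk=(u,\alpha u+z),\qquad u=\delta\nu(k_1+xk_2),\quad
z=\delta^{-1}\nu^{-T}k_2.
\end{equation}

\begin{Pro}\label{pro:low}
Let $a$ be regular, $l$ large and $\delta\leq(\ln l)^{-2}$. If
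$y_l(a)\in\Vc(\delta)$, then
$|S(\lfloor e^l\rfloor,a,b)|\gg e^{dl/2}\delta^{-d/2}$.
\end{Pro}

\begin{proof}
We first estimate \eqref{eq:Sj} using \eqref{eq:hk}. For each $k_2$,
the number of contributing $k_1$ is $\ll\prod(1+e^{-j_i}/\delta)$, and
for them $\alpha u=O(1)$. Any box with sides $e^{j_i}$ contains
$\ll\prod(1+e^{j_i}\delta)$ of the points $z$. It follows that
\begin{equation}\label{eq:edge}
|S_j|\ll e^{dl/2}\delta^{-d/2}\prod_{i=1}^d(\delta+e^{-j_i}).
\end{equation}
Let $R_0$ be a fixed integer. As $R\delta\to0$, \eqref{eq:edge} and
Lemma~\ref{le:tail} show that the $j\notin[0,R_0]^d$ contribute
$\ll(e^{-R_0}+o(1))\,e^{dl/2}\delta^{-d/2}$.

The remaining $S_j$ add up to a sum $S'$ with weight
$f(e^{-l}n)=\prod\chi_{R_0}(n_i)$. Here $f\geq0$ is supported in
$[-1,2]^d$, equals $1$ on $[1/3,2/3]^d$, and has derivatives bounded in
terms of $R_0$. By Lemma~\ref{le:id}, $|S'|^2=e^{dl}Z(\Ac_f,y_l(a))$.
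We compute $Z$ with the representative \eqref{eq:V}.

By the rapid decay of $\Ac_f$, the terms with $k_2\neq0$ give
$O_{R_0}(\delta)$. Write $\theta_1\equiv\delta\nu^T\xi$ with
$|\xi|\leq2\varepsilon$. The terms with $k_2=0$ give
\[
\sum_{u\in\delta\nu\Z^d}\int f(t+u/2)f(t-u/2)\,
e(\xi\cdot u-t\cdot\alpha u)\,dt.
\]
On the support of the integrand,
$|\xi\cdot u-t\cdot\alpha u|\leq12d\varepsilon<1/6$. So the real part
of this sum is at least $\frac12\sum_u\Ac_f(u,0)\geq c\,\delta^{-d}$,
with $c>0$ independent of $R_0$. Choosing $R_0$ large in terms of $d$
finishes the proof.
\end{proof}

\subsection{A sharper upper bound in one variable}
For $d=1$ we use the following estimate of Fedotov and Klopp
\cite[Proposition 4.1]{FK}. Let $a_0=a\in(0,1)$ be irrational,
$b_0=b\in(-1/2,1/2]$ and $N_0=N$. Set
\[
a_{i+1}=\{1/a_i\},\quad N_{i+1}=\lfloor a_iN_i\rfloor,\quad
b_{i+1}\equiv-b_i/a_i+\tfrac12\lfloor1/a_i\rfloor\ ({\rm mod}\ 1),
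\]
with $b_{i+1}\in(-1/2,1/2]$. If $L$ is the last index with $N_L\geq1$,
then
\begin{equation}\label{eq:FK}
|S(N,a,b)|\ll\sqrt N\,\big(|b_L|^{1/2}+a_L^{1/4}\big)^{-1}.
\end{equation}

\begin{Le}\label{le:one}
Let $d=1$, $b\in\R$ and $a$ be irrational. For each large $N$ there is
a reduced fraction $p/q$, with $q\leq N$ and $q\to\infty$ as
$N\to\infty$, such that
\[
|S(N,a,b)|\ll\sqrt N\,\Big(\|2qb\|+\sqrt{q|qa-p|}\Big)^{-1/2}.
\]
\end{Le}

\begin{proof}
Since $S(N,a+1,b)=S(N,a,b+1/2)$, we may take $a$ and $b$ as in
\eqref{eq:FK}. Let $p_i/q_i$ be the convergents of $a$, with $q_0=1$,
and let $\pi_i=a_0\cdots a_i$. Then $q_ia-p_i=(-1)^i\pi_i$ and
$q_L\pi_{L-1}\leq1\leq N\pi_{L-1}$. So $q_L\leq N$ and
$q_L|q_La-p_L|\leq a_L$.

We have $2b_i=a_i(m_i-2b_{i+1})$ with integers
$|m_i|\leq3\lfloor1/a_i\rfloor$. Iterating, we get
\[
2b=\sum_{i<L}m_i(q_ia-p_i)+(-1)^L\,2\pi_{L-1}b_L.
\]
Moreover,
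$\sum_{i<L}|m_i|q_i\leq3\sum_{i<L}(q_{i+1}-q_{i-1})\leq6q_L$.
Multiplying by $q_L$ therefore gives $\|2q_Lb\|\leq6a_L+2|b_L|$. Now
apply \eqref{eq:FK} and take $p/q=p_L/q_L$.
\end{proof}

\section{The proof of Theorem~\ref{th:main}}\label{sec:proof}

\subsection{Reduction to properties of the dynamics}
Define a $G$-invariant probability measure on $Y$ by
\[
\mu(F)=\int_{G/\Gamma}\int_{\T^{2d}}F([h,\theta'])\,d\theta'\,dh.
\]
If $\theta\in\T^{2d}$ has finite order $s$, define $\mu_\theta$ in the
same way, averaging $\theta'$ over the finite orbit $\Gamma\theta$.
Equivalently, $\mu_\theta(F)$ is the mean of $F([h,\theta])$ over
$G/\Gamma(2s)$.

Given $A\geq1$, we call an integer $l$
\begin{itemize}
\item \emph{resonant} if $s_l\leq l^A$ and $\|s_lb\|\leq l^{-A}e^{-l}$;
\item \emph{non resonant} if $\|sb\|>l^Ae^{-l}$ for all $1\leq s\leq l^A$;
\item \emph{exceptional} otherwise.
\end{itemize}
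For resonant $l$, let $b^{(l)}$ be the point of $s_l^{-1}\Z^d$ nearest
to $b$. It has order $s_l$, and we put $\mu_l=\mu_{(b^{(l)},0)}$. For
non resonant $l$ one has $s_l>l^A$, and we put $\mu_l=\mu$.

Exceptional integers are rare:
\begin{equation}\label{eq:exc}
\sum_{l\text{ exceptional}}l^{-c}<\infty\qquad\text{for every }c>0.
\end{equation}
Indeed, for large $L$, at most one rational point $r/s$ satisfies
$s\leq(2L)^A$ and $|sb-r|\leq(2L)^Ae^{-L}$. If $[L,2L]$ contains an
exceptional $l$, this point exists, and its least denominator $s$
satisfies $l^{-A}<e^l\|sb\|\leq l^A$. This leaves $O_A(\ln L)$ values
of $l$ in $[L,2L]$.

A function $F$ on $Y$ is called \emph{$P$-tame} if $|F|\leq1$, $F$ is
$P$-Lipschitz, and $F$ vanishes where $\hgt>P$. The following three
statements are proved in section~\ref{sec:dyn}.

\begin{Pro}\label{pro:corr}
For each $B\geq1$ there are $A,A'\geq B$ with the following property.
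Let $l$ be large and not exceptional, let $F$ and $F'$ be $l^B$-tame,
and let $0\leq m\leq l-A'\ln l$. Then
\begin{gather}
\int F(y_l(a))\,da=\mu_l(F)+O(l^{-3}),\label{eq:single}\\
\int F'(y_m(a))F(y_l(a))\,da=\mu_l(F)\int F'(y_m(a))\,da+O(l^{-3}).
\label{eq:double}
\end{gather}
In addition, $\mes\{a;\ \hgt(y_l(a))>l^3\}\ll l^{-3}$ for all large $l$.
\end{Pro}

\begin{Le}\label{le:U}
Let $d\geq2$. Then $\mu(\Uc(\eta,K))\ll K^d\eta^{d+2}$. If $\theta$ has
order $s$, then
$\mu_\theta(\Uc(\eta,K))\ll K^d\eta^{d+2}+\eta^{d+1}s^{-d}$.
\end{Le}

\begin{Le}\label{le:F}
For small $\eta>0$, put $\delta=4\eta^{1/d}/\varepsilon$. There are non
negative $O(\delta^{-2})$-tame functions $F_\eta$ and $\tilde F_\eta$
with the following properties.
\begin{enumerate}
\item $F_\eta$ vanishes outside $\Vc(\delta)$.
\item $\mu(F_\eta)\gg\eta^{d+2}$. If $\theta=(b',0)$ has order $s$,
then $\mu_\theta(F_\eta)\gg\eta^{d+1}w(s,\eta)$. For each of these
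measures, the integrals of $F_\eta$ and $\tilde F_\eta$ are comparable.
\item For $\eta'\leq\eta$ and $t=l-m\geq0$,
\[
\int F_\eta(y_m(a))F_{\eta'}(y_l(a))\,da
\ll\big((1+t)e^{-t}+\eta'^2\big)\int\tilde F_\eta(y_m(a))\,da.
\]
\end{enumerate}
\end{Le}

We shall also use that $w(s,\eta)$ is non decreasing in $\eta$ and
that, for every $\beta>0$,
\begin{equation}\label{eq:w}
\max(\eta,s^{-d})^{1+\beta}\ll_\beta w(s,\eta)\leq\eta+s^{-d},
\qquad0<\eta\leq1.
\end{equation}
Put $c_0=1/(2d+5)$. By \eqref{eq:w}, $\Sigma(b,g)<\infty$ implies
$\sum g^{2d+5}(l)<\infty$. As $g$ is monotone, we obtain
\begin{equation}\label{eq:small}
\Sigma(b,g)<\infty\quad\Longrightarrow\quad g(l)=o(l^{-c_0}).
\end{equation}

\subsection{The proof of the implication \eqref{eq:conv}}
Increasing $g(l)$ to $\max(g(l),1/l)$ keeps the series convergent. So
we assume $1/l\leq g(l)\leq l^{-c_0}$ for large $l$. Write
$\eta=g^2(l)$.

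\subsubsection{The case $d\geq2$}
Take $B=9$ in Proposition~\ref{pro:corr}. With the notation of
Proposition~\ref{pro:up}, let $X_{l,j}$ be the set of $a$ such that
$E_jy_l(a)\in\Uc(\eta_j,K_j)$. Let
\[
\mathcal E=E_j^{-1}\Uc(\eta_j,K_j)\cap\{\hgt\leq l^3\},\qquad
F=\max\big(0,1-l^9\operatorname{dist}(\cdot,\mathcal E)\big).
\]
The function $F$ is $l^9$-tame. The map $E_j$ expands distances by
$O(e^{2R})=O(l^8)$. A displacement by $o(1)$ multiplies $\Delta$ and
$1+\rho/K_j$ by $1+o(1)$. Hence $F$ vanishes outside
$E_j^{-1}\Uc(2\eta_j,K_j)$.

Note that $K_j^d\eta_j^{d+1}=\eta^{d+1}e^{-\jj/2}$. If $l$ is not
exceptional, Proposition~\ref{pro:corr}, Lemma~\ref{le:U} and the
invariance of $\mu_l$ give
\[
\mes X_{l,j}\ll e^{-\jj/2}\eta^{d+1}w(s_l,\eta)+l^{-3}.
\]
If $l$ is exceptional, we replace $b$ by $0$. This makes $\rho=0$, so
it can only enlarge $X_{l,j}$, and it makes $l$ resonant. Thus
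$\mes X_{l,j}\ll e^{-\jj/2}\eta^{d+1}+l^{-3}$.

By \eqref{eq:exc}, $\sum_l\sum_{j\in[0,R_l]^d}\mes X_{l,j}$ converges.
By the Borel--Cantelli lemma and Proposition~\ref{pro:up}, for almost
every $a$ and large $l$ we have $g(l)|S(N,a,b)|\ll N^{d/2}$ whenever
$e^l\leq N\leq e^{l+1}$. As $g(\ln N)\leq g(l)$, this proves
\eqref{eq:conv}.

\subsubsection{The case $d=1$}
Suppose that $a$ is irrational and that $\Lambda(a,b,g)$ exceeds a
large absolute constant. By Lemma~\ref{le:one}, infinitely many reduced
fractions $p/q$ satisfy
\[
|a-p/q|\leq\eta^2/q^2,\qquad\|2qb\|\leq\eta/2,
\]
where $\eta=g^2(l)$ and $l=\lfloor\ln q\rfloor$. By the Borel--Cantelli
lemma, it is enough to show that $\sum g^4(l)T_l<\infty$, where
\[
T_l=\sum_{e^l\leq q<e^{l+1},\ \|2qb\|\leq\eta/2}\frac{\varphi(q)}{q^2}.
\]
Take $A=3$. Since $T_l\ll1$, \eqref{eq:exc} disposes of the exceptional
$l$. For the other large $l$ we check that $T_l\ll w(s_l,\eta)$.

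Let $l$ be resonant and $s=s_l$. The $q$ in $T_l$ satisfy
$\|2qb^{(l)}\|\leq\eta$. If $s\eta\geq1$, they lie in $O(s\eta)$
classes modulo $s$, and $T_l\ll\eta$. If $s\eta<1$, then $s$ divides
$2q$. In that case $\varphi(q)/q\leq2\varphi(s)/s$, and
$T_l\ll\varphi(s)/s^2$.

Let $l$ be non resonant. By Dirichlet's theorem there is a reduced
$r/s$ with $s\leq e^ll^{-3}$ and $|sb-r|\leq l^3e^{-l}\leq1/s$.
Necessarily $s>l^3\geq1/\eta$. Among $s$ consecutive integers $n$, only
$O(s\eta)$ satisfy $\|nb\|\leq\eta$. So $T_l\ll\eta=w(s_l,\eta)$, and
\eqref{eq:conv} follows.

\subsection{The proof of the implication \eqref{eq:div}}
Decreasing $g(x)$ to $\min(g(x),x^{-c_0})$ keeps the series divergent:
otherwise, by \eqref{eq:small}, only finitely many terms would have
changed. So we assume $g(l)\leq l^{-c_0}$.

Take $B=5$ in Proposition~\ref{pro:corr}. Let $\mathcal L$ be the set
of large, non exceptional $l$ with $g(l)\geq1/l$. By \eqref{eq:exc},
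the terms of $\Sigma(b,g)$ with $l\notin\mathcal L$ have a finite sum.
For $l\in\mathcal L$, the functions of Lemma~\ref{le:F} with
$\eta=g^2(l)$ are $l^5$-tame. Put
\[
f_l(a)=F_{g^2(l)}(y_l(a)),\qquad p_l=\mu_l(F_{g^2(l)}).
\]
For non resonant $l\in\mathcal L$ we have $s_l>l^5$, so
$w(s_l,g^2(l))\ll g^2(l)$. Hence Lemma~\ref{le:F}(2) shows that
$\sum_{l\in\mathcal L}p_l=\infty$.

Let $\mathfrak N_L$ and $\Pi_L$ be the sums of $f_l$ and of $p_l$ over
$l\in\mathcal L$, $l\leq L$. By \eqref{eq:single},
$\int\mathfrak N_L=\Pi_L+O(1)$. For $m\leq l-A'\ln l$,
Proposition~\ref{pro:corr} gives
\[
\int f_mf_l=p_mp_l+O(p_lm^{-3}+l^{-3}).
\]
For each $m$ there remain $O(\ln m)$ values $l\geq m$. By
Lemma~\ref{le:F} and \eqref{eq:single}, the sum of $\int f_mf_l$ over
these values is
\[
\ll\big(1+g^4(m)\ln m\big)(p_m+m^{-3})\ll p_m+m^{-3}.
\]
Thus $\int\mathfrak N_L^2\leq\Pi_L^2+O(\Pi_L+1)$. Chebyshev's
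inequality yields $\mes\{\mathfrak N_L\leq\Pi_L/2\}\to0$.

So, for almost every $a$, we have $f_l(a)>0$ for infinitely many $l$.
For these $l$ and $N=\lfloor e^l\rfloor$, Proposition~\ref{pro:low}
gives $g(l)|S(N,a,b)|\gg N^{d/2}$. As $g(\ln N)\geq g(l)$, we obtain
\eqref{eq:div}.

The last assertion of Theorem~\ref{th:main} follows by applying the two
implications to $g/n$, $n=1,2,\dots$\qed

\section{Analysis of the dynamics}\label{sec:dyn}

\subsection{Effective equidistribution}
We begin with an estimate for a single lattice vector.

\begin{Le}\label{le:vec}
Let $|h|\leq P$, $0<K\leq e^t/(2P)$ and $k\in\Z^{2d}\setminus\{0\}$.
The set of $|a|\leq1$ with $|D_tU_ahk|\leq K$ is empty unless
$|k|\leq4PKe^t$, and its measure is $\ll(PKe^{-t}/|k|)^d$. The union of
these sets over $k$ has measure $\ll(PK)^{2d}$.
\end{Le}

\begin{proof}
Write $hk=(u,v)$. As $|h^{-1}|=|h|$, we have $|hk|\geq|k|/P$. On the
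set in question, $|u|\leq Ke^t$ and $|au+v|\leq Ke^{-t}\leq|hk|/2$. The
second inequality forces $|u|\geq|hk|/4$, and it defines a set of
measure $\ll(Ke^{-t}/|u|)^d$. This gives the first two assertions. The
third follows by summing over $k$.
\end{proof}

We use exponential mixing in the following form. There are $c>0$ and
$n_0$, depending only on $d$, such that, for all $q\geq1$, $t\geq0$ and
$f_1,f_2\in C_c^\infty(G/\Gamma(q))$,
\begin{equation}\label{eq:mix}
\Big|\int(f_1\circ D_t)\,f_2-\int f_1\int f_2\Big|
\ll e^{-ct}\,|f_1|_{C^{n_0}}|f_2|_{C^{n_0}}.
\end{equation}
Here the measure has mass one, and derivatives are taken along the left
action of $G$. The decay estimate is in \cite[Section 3]{KS} and
\cite[Section 2.4]{KM}. The spectral gap it requires is uniform in $q$,
by property (T) for $d\geq2$ and by Selberg's theorem \cite{Se} for
$d=1$.

\begin{Th}\label{th:equi}
There is $C_0=C_0(d)$ with the following property. Let $P\geq2$, let
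$F$ be $P$-tame, and let $\psi\leq P$ be a $P$-Lipschitz probability
density on $\Sym_d(\R)$ supported in $|a|\leq1$. Put
\[
\Phi_t(y)=\int\psi(a)F(D_tU_ay)\,da.
\]
Let $y=[h,\theta]$ with $|h|\leq P$, and let $t\geq C_0\ln P$.
\begin{enumerate}
\item If $\theta$ has order at most $P$, then
$\Phi_t(y)=\mu_\theta(F)+O(1/P)$.
\item If $t\leq P$ and $\|q\theta\|>P^{C_0}e^{-t}$ for all
$1\leq q\leq P^{C_0}$, then $\Phi_t(y)=\mu(F)+O(1/P)$.
\end{enumerate}
\end{Th}

Part (1) is Margulis' thickening argument, see \cite{KM}. Results like
(2) are due to Str\"ombergsson \cite{St} for $d=1$ and to Kim \cite{Ki}
for the special linear group. Our proof of (2) follows the strategy of
\cite{Ki}, which goes back to \cite{BFLM}: a failure of
equidistribution forces concentration in the torus at an earlier time.

\begin{proof}
We first note that, for all $t\geq0$, $y'\in Y$ and $h_1\in G$ near $I$,
\begin{equation}\label{eq:lip}
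|\Phi_t(h_1y')-\Phi_t(y')|\ll P\,|h_1-I|.
\end{equation}
To see this, write $U_ah_1=pU_{a'}$ with $p$ block upper triangular.
Then $|p-I|\ll|h_1-I|$, and the map $a\mapsto a'$ is within
$O(|h_1-I|)$ of the identity in $C^1$. Moreover,
$|D_tpD_{-t}-I|\ll|p-I|$. Changing the variable to $a'$ gives
\eqref{eq:lip}.

\emph{Proof of {\rm(1)}.} Let $s$ be the order of $\theta$, and regard
$F([\,\cdot\,,\theta])$ as a function on $G/\Gamma(2s)$. Let $\omega$
be a smooth approximate identity on $G$ at scale $P^{-2}$. Replace $F$
by its left convolution $F_1$ with $\omega$, and then $\Phi_t(y)$ by
$\int\omega(h_1)\Phi_t(h_1y)\,dh_1$. By \eqref{eq:lip}, the total error
is $O(1/P)$. We are left with
\[
\int_G\Psi(h_2)F_1(D_th_2h)\,dh_2,\qquad
\Psi(h_2)=\int\psi(a)\,\omega(U_{-a}h_2)\,da.
\]
Now periodize $\Psi(\,\cdot\,h^{-1})$ over $\Gamma(2s)$. At each point,
$P^{O(1)}$ terms are nonzero, and $\Gamma(2s)$ has index $P^{O(1)}$ in
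$\Gamma$. We obtain a probability density on $G/\Gamma(2s)$ whose
$C^{n_0}$ norm, like that of $F_1$, is $P^{O(1)}$. So (1) follows from
\eqref{eq:mix}.

\emph{Proof of {\rm(2)}.} The average of $F$ over $\theta$ is
$O(P)$-tame and is covered by (1) with $\theta=0$. After subtracting it
and dividing by a constant, we may assume that $F$ has mean zero in
$\theta$. Put $\tau=t/2$ and $M=e^\tau$. Below, the exponents in
$P^{O(1)}$ do not depend on $C_0$.

Since $D_\tau U_{a'}D_\tau U_a=D_tU_{a+e^{-t}a'}$, we have
\[
\Phi_t(y)=\int\psi(a)\,\Phi_\tau(D_\tau U_ay)\,da+O(Pe^{-t}).
\]
It is enough to prove that $\Phi_\tau(D_\tau U_ay)\ll P^{-2}$ outside a
set of $a$ of measure $O(P^{-2})$. By \eqref{eq:height} and
Lemma~\ref{le:vec} with $K=P^{-2}$, we may restrict to those $a$ for
which $\hgt(D_\tau U_ay)\leq P_1$, where $P_1\asymp P^2$.

\emph{Step 1: $\Phi_\tau$ is large on few balls.} Fix $h'$ with
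$|h'|\leq P_1$. Average $F$ over the translations $\xi$ against a
Schwartz probability density at scale $P^{-3}$ whose Fourier transform
is supported in the ball of radius $P^3$. This changes $F$ by
$O(P^{-2})$. The $k$-th Fourier coefficient of the new function at
$[h'',\,\cdot\,]$ vanishes unless $0<|h''k|\leq P^3$. By
Lemma~\ref{le:vec},
\[
\Phi_\tau([h',\theta'])=\sum_{0<|k|\leq P^{O(1)}M}c_k\,e(k\cdot\theta')
+O(P^{-2}),\qquad|c_k|\leq\frac{P^{O(1)}}{(M|k|)^d}.
\]
As $\ln M\leq P$, we get $\sum|c_k|^2\leq P^{O(1)}M^{-2d}$. By the
large sieve inequality on $\T^{2d}$, the squared moduli of this
trigonometric polynomial at $1/M$-separated points have sum at most
$(P^{O(1)}M)^{2d}\sum|c_k|^2\leq P^{O(1)}$. So its modulus exceeds
$P^{-2}$ only on $P^{O(1)}$ balls of radius $1/M$.

The set $\{|h'|\leq P_1\}$ is covered by $P^{O(1)}$ sets of the form
$\{h_1h';\ |h_1-I|\leq P^{-3}\}$. By \eqref{eq:lip}, there is therefore
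a union $\mathcal B\subset\T^{2d}$ of $P^{O(1)}$ balls of radius $1/M$
such that
\[
\Phi_\tau([h',\theta'])\ll P^{-2}\qquad
\text{if }|h'|\leq P_1\text{ and }\theta'\notin\mathcal B.
\]

\emph{Step 2: these balls are seldom visited.} Suppose that, for a set
of $|a|\leq1$ of measure at least $P^{-2}$, there is $\gamma\in\Gamma$
with $|D_\tau U_ah\gamma|\leq P_1$ and $\gamma^T\theta\in\mathcal B$.
Let $\mathcal K$ be the set of the first columns of these $\gamma$. For
$k\in\mathcal K$, the number $k\cdot\theta$ lies in one of $P^{O(1)}$
arcs of length $2/M$. By Lemma~\ref{le:vec}, $|k|\leq X:=4PP_1M$ and
\[
P^{-2}\leq P^{O(1)}M^{-d}\sum_{k\in\mathcal K}|k|^{-d}
\leq P^{O(1)}M^{-d}\,(\#\mathcal K)^{1/2}.
\]
So $\#\mathcal K\geq P^{-O(1)}M^{2d}$.

Fix a coordinate $\theta^{(i)}$ of $\theta$, $1\leq i\leq2d$. Some line
parallel to the $i$-th axis contains $H\geq P^{-O(1)}M$ points of
$\mathcal K$ associated with the same arc. Taking differences, we find
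$H$ points of the unimodular lattice
$\{(n,n\theta^{(i)}-p);\ n,p\in\Z\}$ in the rectangle
$[-2X,2X]\times[-2/M,2/M]$, whose area is $P^{O(1)}$.

If a symmetric convex set contains two independent points of a
unimodular planar lattice, its number of lattice points is at most a
constant times its area. So, for $C_0$ large, our $H$ points are
multiples of a single lattice point. This gives an integer $q_i$ with
\[
1\leq q_i\ll X/H\leq P^{O(1)},\qquad
\|q_i\theta^{(i)}\|\ll(MH)^{-1}\leq P^{O(1)}e^{-t}.
\]
For $C_0$ large, $q=q_1\cdots q_{2d}$ contradicts the hypothesis of
(2). The theorem is proved.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:corr}}
The height estimate follows from \eqref{eq:height} and
Lemma~\ref{le:vec}. Formula \eqref{eq:single} is the case $m=0$ of
\eqref{eq:double}, with $F'=1$ on the compact set of all $y_0(a)$. To
prove \eqref{eq:double} we average locally, as in \cite{KSW}.

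Let $\psi$ be a smooth approximate identity on $\Sym_d(\R)$ at scale
$l^{-B-3}$. Fix $B_1\geq B+3$ so that $\psi$ satisfies the hypotheses
of Theorem~\ref{th:equi} with $P=l^{B_1}$, and put $A=(C_0+1)B_1$. By
\eqref{eq:shift} and the translation invariance of $da$,
\begin{equation}\label{eq:local}
\int F'(y_m(a))F(y_l(a))\,da
=\int F'(y_m(a))\,\Phi_{l-m}(y_m(a))\,da+O(l^{-3}).
\end{equation}
If $F'(y_m(a))\neq0$, then $y_m(a)=[h,\theta]$, where
$h=D_mU_a\gamma$, $|h|\leq l^B$ and $\theta=\gamma^T(b,0)$ for some
$\gamma\in\Gamma$.

Let $l$ be resonant. Replacing $b$ by $b^{(l)}$ moves $y_m(a)$ and
$y_l(a)$ by $O(l^{-A})$, so it changes both sides of \eqref{eq:double}
by $O(l^{-3})$. After this replacement, $\theta$ has order
$s_l\leq l^A$ and $\mu_\theta=\mu_l$. If $A'\geq C_0A$, we conclude by
\eqref{eq:local} and Theorem~\ref{th:equi}(1), with $l^A$ in place of
$P$.

Let $l$ be non resonant. By \eqref{eq:local} and
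Theorem~\ref{th:equi}(2), it suffices to bound the measure of the $a$
for which $\|q\theta\|\leq P^{C_0}e^{m-l}$ with some $q\leq P^{C_0}$.
Applying $h^{-T}$, we find for such $a$ a vector $k\in\Z^{2d}$ with
\[
e^m|qb-k_1+ak_2|\leq\lambda,\qquad e^{-m}|k_2|\leq\lambda,\qquad
\lambda=P^{C_0+1}e^{m-l}.
\]
The case $k_2=0$ would give $\|qb\|\leq l^Ae^{-l}$, which is excluded.
There are $\ll(\lambda e^m)^d$ nonzero values of $k_2$, and each
confines $a$ to a set of measure $\ll(\lambda e^{-m})^d$. The total
measure is $\ll P^{C_0}\lambda^{2d}$, which is at most $l^{-3}$ if $A'$
is large enough.\qed

\subsection{Proof of Lemma~\ref{le:U}}
The condition defining $\Uc(\eta,K)$ is invariant under all of
${\rm Sp}(2d,\Z)$, so we may compute with this group instead of
$\Gamma$. It is transitive on the Lagrangians, and also on the points
of order $s$ in $\T^{2d}$, of which there are $\gg s^{2d}$.

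For $W=\Z^d\times\{0\}$ and the point $[oL_\nu V_x,\theta']$, one has
\[
\Delta=|\det\nu|,\qquad\rho=\min_{n\in\Z^d}|\nu^{-T}(2\theta'_1+n)|.
\]
Bound the indicator of $\Uc(\eta,K)$ by a sum over the Lagrangians and
unfold. The measure in question is
$\ll\int_0^\eta\Delta^d\,p(\Delta)\,d\Delta$, where $p(\Delta)$ is the
probability that $\rho\leq r:=K\eta/\Delta$. Here $\theta'$ is random
and $\nu^{-T}\Z^d$ is a random lattice of covolume $1/\Delta$.

For $\mu$, clearly $p(\Delta)\ll\Delta r^d$. For $\mu_\theta$, the
point $2\theta'_1$ lies in $s^{-1}\Z^d/\Z^d$ and takes each value with
probability $\ll s^{-d}$. By Siegel's mean value theorem \cite{Si}, the
mean number of points of $s^{-1}\nu^{-T}\Z^d$ in the ball of radius $r$
is $1+O(s^d\Delta r^d)$. So $p(\Delta)\ll s^{-d}+\Delta r^d$.
Integrating in $\Delta$ gives both bounds.\qed

\subsection{Proof of Lemma~\ref{le:F}}
Fix a smooth function $\Psi_0(\alpha,\nu,x)\geq0$, not identically
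zero, supported in $|\alpha|\leq\varepsilon$,
$|\nu-I|\leq\varepsilon$, $|x|\leq1$. Fix a second one,
$\tilde\Psi_0$, supported in the same set with $|\alpha|\leq3\varepsilon$
allowed, such that
$\Psi_0(\alpha+a',\nu,x)\leq\tilde\Psi_0(\alpha,\nu,x)$ for
$|a'|\leq\varepsilon$. Let
$\Psi(U_\alpha L_{\delta\nu}V_x)=\Psi_0(\alpha,\nu,x)$, extended by
zero to $G$. Set
\[
F_\eta([h,\theta])=\sum_{\gamma\in\Gamma}\Psi(h\gamma)\,
\zeta(\gamma^T\theta),\qquad
\zeta(\theta)=\max\Big(0,1-\frac{\|\theta_1\|}{\varepsilon\delta}\Big),
\]
and define $\tilde F_\eta$ likewise from $\tilde\Psi_0$. Property (1)
is clear.

If $h$ and $h'$ lie in the support of $\tilde\Psi$, then $h^{-1}h'$ is
bounded, because
$L_{\delta I}^{-1}U_\alpha L_{\delta I}=U_{\delta^2\alpha}$. So the sums
have $O(1)$ nonzero terms, and we can normalize $\Psi_0$ and
$\tilde\Psi_0$ so that $\tilde F_\eta\leq1$. On the support,
$|h|\ll\delta^{-1}$. Along the action of $G\ltimes\R^{2d}$, the
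derivatives of $\alpha$, $\nu$ and $\theta_1/\delta$ are $O(1)$, and
those of $x$ are $O(\delta^{-2})$. This proves tameness.

\emph{Proof of {\rm(2)}.} Both $\int_G\Psi$ and $\int_G\tilde\Psi$ are
$\asymp\delta^{d(d+1)}\asymp\eta^{d+1}$. By unfolding, the integrals of
$F_\eta$ and $\tilde F_\eta$ are comparable to $\eta^{d+1}$ times the
mean of $\zeta$. Over $\T^{2d}$, this mean is $\asymp\eta$.

Now let $\theta=(b',0)$ have order $s$. By the Chinese remainder
theorem, every point of order $s$ of the form $(2k_1,k_2)/s$ can be
written in this form with $(2k_1,k_2)$ primitive. So all such points
lie in one $\Gamma$-orbit, which contains $J\theta$ and hence $\theta$.
At these points $\zeta\geq1/2$ if $|k_1|\leq s\eta^{1/d}$. For given
$k_1$, the number of admissible $k_2$ modulo $s$ is
\[
s^d\prod_{p\mid s,\ p\mid2k_1}(1-p^{-d}),
\]
the product being over primes. For $d\geq2$ this is $\gg s^d$, and
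there are $\gg1+s^d\eta$ values of $k_1$. For $d=1$ it equals
$\varphi(s)$ when $k_1=0$, and it is at least $s\varphi(k_1)/(2k_1)$
when $k_1\geq1$. The sum of the latter over $k_1\leq s\eta$ is
$\gg s^2\eta$ if $s\eta\geq1$. As the orbit has at most $s^{2d}$
points, the mean of $\zeta$ is $\gg w(s,\eta)$ in all cases.

\emph{Proof of {\rm(3)}.} For $|a'|\leq\varepsilon$ we have
$F_\eta(U_{a'}y)\leq\tilde F_\eta(y)$. By \eqref{eq:shift}, it suffices
to show that, when $\tilde F_\eta(y)\neq0$,
\[
\mes\{|a'|\leq\varepsilon;\ F_{\eta'}(D_tU_{a'}y)\neq0\}
\ll(1+t)e^{-t}+\eta'^2.
\]
Let $\delta'\leq\delta$ correspond to $\eta'$. The lattices in
$\Vc(\delta')$ have a nonzero vector of length at most $2\delta'$. In
the notation \eqref{eq:hk}, some $k\neq0$ must therefore satisfy
\[
|u|\leq2\delta'e^t,\qquad|(\alpha+a')u+z|\leq2\delta'e^{-t}.
\]
Each $k$ accounts for a measure $\ll(\delta'e^{-t}/|u|)^d$. Those with
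$k_2=0$ contribute
\[
\ll e^{-dt}\sum_{0<|k_1|\ll e^t}|k_1|^{-d}\ll(1+t)e^{-t}.
\]
If $k_2\neq0$, then $|z|\gg1/\delta$, and the second inequality forces
$|z|\leq|u|$. The number of such $k$ with $|u|\leq r$ is
$\ll(r\delta)^d(r/\delta)^d=r^{2d}$. Summing over dyadic
$r\ll\delta'e^t$, we find that they contribute
$\ll\delta'^{2d}\ll\eta'^2$.\qed

\section{The proofs of Theorems~\ref{th:brjuno} and~\ref{th:log}}
\label{sec:cor}

We first describe $s_l$ when $d=1$ and $b$ is irrational, with
convergents $p_k/q_k$. Put
$\lambda_k=-\ln|b-p_k/q_k|=\ln(q_kq_{k+1})+O(1)$. Then
\begin{equation}\label{eq:cf}
q_k/2\leq s_l\leq q_k\qquad\text{for }\lambda_{k-1}<l\leq\lambda_k.
\end{equation}
The upper bound is clear. For the lower one, a fraction $r/s$ closer to
$b$ than $p_{k-1}/q_{k-1}$ satisfies
$1/(sq_{k-1})\leq2e^{-\lambda_{k-1}}\leq2/(q_{k-1}q_k)$.

Below, functions $g$ defined on the integers are extended as step
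functions.

\subsection{Proof of Theorem~\ref{th:brjuno}}
The reformulation for $d=1$ follows from \eqref{eq:cf}, since
$\sum q_k^{-3}(1+\ln q_{k-1})$ always converges. Put $x_l=s_l^{-d}$,
which is non increasing.

Assume (2) and fix $c>0$. The $l$ with $c^2g^2(l)<x_l$ contribute
$O_c(\sum x_l^{d+2})$ both to $\Sigma(b,cg)$ and to $\sum g^{2d+4}(l)$.
For the other $l$, the terms of the two series are comparable. So (1)
follows from Theorem~\ref{th:main}.

Assume that (2) fails. Let $l_i$, $i\geq1$, be the first index at which
the partial sums of $\sum x_l^{d+2}$ reach $2^{(d+2)i}$. Let $u_l=1$ if
$d\geq2$ and $u_l=\varphi(s_l)/s_l$ if $d=1$, and put
\[
z_i=2^{-(d+1)i}\sum_{l\leq l_i}u_lx_l^{d+2}.
\]
Given numbers $\alpha_i\in[0,1/2]$, infinitely many of them nonzero,
define a non increasing $g$ by
\[
g^2(l)=\omega_lx_l,\qquad\omega_l=\max\{\alpha_i2^{-i};\ l_i\geq l\}.
\]
Then, for $0<c\leq1$,
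\[
\sum_lg^{2d+4}(l)\asymp\sum_i\alpha_i^{d+2},\qquad
\Sigma(b,cg)\asymp_c\sum_l\omega_l^{d+1}u_lx_l^{d+2}
\leq\sum_i\alpha_i^{d+1}z_i.
\]

If $\liminf z_i=0$, take $\alpha_i=1/2$ on an infinite set of indices
over which $\sum z_i<\infty$, and $\alpha_i=0$ elsewhere. Then
$\sum g^{2d+4}(l)$ diverges while $\Sigma(b,g)$ converges.

If $\liminf z_i>0$, take $\alpha_i=\frac12i^{-1/(d+1)}$. Then
$\sum g^{2d+4}(l)$ converges. Summation by parts gives
\[
\sum_l\omega_l^{d+1}u_lx_l^{d+2}\geq\frac34\sum_i\alpha_i^{d+1}z_i=\infty,
\]
so $\Sigma(b,cg)=\infty$ for every $c>0$. In both cases
Theorem~\ref{th:main} shows that (1) fails.\qed

\subsection{Proof of Theorem~\ref{th:log}}
Let $\kappa_0$ be the asserted value, and take $g(x)=(1+x)^{-\kappa}$
with $\kappa>0$. By \eqref{eq:w}, $\Sigma(b,g)$ converges if
$\kappa>\kappa_0$ and diverges if $\kappa<1/(2d+4)$.

Let $\kappa<(1-d\sigma)/(2d+2)$ and let $\beta>0$ be small. For
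infinitely many $L$ we have $s_L\leq L^{\sigma+\beta}$. For these $L$,
the terms with $l\leq L$ have sum
\[
\gg_\beta L^{1-(2d+2)\kappa-d(\sigma+\beta)(1+\beta)},
\]
which is unbounded. So the series diverges again, and
Theorem~\ref{th:main} gives the formula.

Rational $b$ have $\sigma=0$. Given $0<\sigma<\infty$, take
$b=(b',0,\dots,0)$, where the convergents of $b'$ satisfy
$\ln q_{k+1}\asymp q_k^{1/\sigma}$. By \eqref{eq:cf}, this $b$ realizes
$\sigma$.\qed

\subsection{A finite positive upper limit}\label{sec:example}
Let $d=1$. Put $Q_k=n_k!$, where $n_1=3$ and $n_{k+1}$ is the least
integer with $\ln Q_{k+1}\geq Q_k^3$. Let $b=\sum1/Q_k$ and
$g(l)=s_l^{-1/2}$.

Since $Q_k^2$ divides $Q_{k+1}$, the $k$-th partial sum of $b$ has
denominator exactly $Q_k$. It is a convergent of $b$, and the next
convergent has denominator $\asymp Q_{k+1}/Q_k$. So the denominators
$q_i$ other than the $Q_k$ satisfy $q_{i+1}\ll q_i^2$, and their ranges
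in \eqref{eq:cf} give a finite contribution to $\sum s_l^{-3}$.

The range belonging to $Q_k$ contains $\asymp Q_k^3$ integers $l$. In
it, $s_l=Q_k$ as soon as $e^l>2Q_k^2$, that is, with $O(\ln Q_k)$
exceptions. Therefore $\Sigma(b,g)=\sum s_l^{-3}=\infty$, whereas
\[
\Sigma(b,g/2)\ll\sum_l\frac{\varphi(s_l)}{s_l^4}
\ll1+\sum_k\frac{\varphi(Q_k)}{Q_k}\ll1+\sum_k\frac1{\ln n_k}<\infty.
\]
By Theorem~\ref{th:main}, $1/C\leq\Lambda(a,b,g)\leq2C$ for almost
every $a$.

\end{document}
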